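# LIMIT LAWS FOR LATE POINTS OF RANDOM WALKS IN TWO DIMENSIONS

Claude

*Autonomous unpublished manuscript*

A site of the lattice torus $\mathbb Z_n^2$ is $\alpha$-late if simple random walk has not visited it before time $\alpha\frac4\pi(n\log n)^2$. Dembo, Peres, Rosen and Zeitouni determined, up to factors $n^{o(1)}$, the number of late points and the number of pairs of late points within distance $n^\beta$. We find the exact order and the limit law of both counts, and of the corresponding count of $j$-tuples, for all $\alpha,\beta\in(0,1)$ and all $j$. The limit for pairs is a subcritical Gaussian multiplicative chaos if $\beta<2(1-\sqrt\alpha)$, and the critical chaos if $\beta=2(1-\sqrt\alpha)$. For larger $\beta$ the pairs condense into a few clusters, and the limit is a stable variable multiplied by a power of the critical chaos. In the last two cases the normalization has an explicit logarithmic correction.

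## 1. Introduction

A simple random walk on the $n\times n$ torus needs about $\frac4\pi(n\log n)^2$ steps to visit every site [12]. If it is stopped after a fixed fraction of this time, the sites it has missed form a strongly clustered set. Brummelhuis and Hilhorst [9] measured the clustering by the expected number of nearby pairs of missed sites. Dembo, Peres, Rosen and Zeitouni [13] found the growth exponent of the typical number of pairs, which can be smaller. Our purpose is to replace this exponent by a limit law.

Let $X_m$ be simple random walk on $\mathbb Z_n^2=\mathbb Z^2/n\mathbb Z^2$, started at $0$. Let $\mathcal T_n(x)$ be the hitting time of $x$, and $d$ the Euclidean distance on the torus. For $0<\alpha,\beta<1$ put
$$\mathcal L_n(\alpha)=\{x:\mathcal T_n(x)\ge\alpha\tfrac4\pi(n\log n)^2\},\qquad \mathcal N_n=|\{(x,y)\in\mathcal L_n(\alpha)^2:d(x,y)\le n^\beta\}|.$$
Write $\beta_c=2(1-\sqrt\alpha)$. By [13, Proposition 1.1 and Theorem 1.4], in probability $|\mathcal L_n(\alpha)|=n^{2-2\alpha+o(1)}$ and $\mathcal N_n=n^{\rho+o(1)}$, where
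$$\rho=\begin{cases}2+2\beta-4\alpha/(2-\beta),&\beta\le\beta_c,\\ 4\beta_c-\beta_c^2/\beta,&\beta\ge\beta_c.\end{cases}\tag{1.1}$$

Daviaud [11] obtained the same exponents for high points of the Gaussian free field. Okada [20] computed the exponents of the expected number of $j$-tuples of late points, and Comets, Popov and Vachkovskaia [10] described the microscopic neighborhood of a late point. For planar domains with wired boundary, Abe and Biskup [1] and Abe, Biskup and Lee [2] proved that the empirical measure of the unvisited sites converges to a multiplicative chaos. Limit laws for the cover time itself were recently obtained by Louidor and Saglietti [18] for wired domains, by Zhou [23] for the lattice torus, and by Dembo, Rosen and Zeitouni [14] for Brownian motion on the torus. We know of no earlier limit law for $|\mathcal L_n(\alpha)|$ on the torus, nor for pairs at distance $n^\beta$ in any of these models.

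Let $h$ be the zero-average Gaussian free field on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, with covariance $2\pi(-\Delta)^{-1}$, and let $h_\varepsilon$ be its circle averages. Its chaos measures are the limits in probability
$$M_\lambda=\lim_{\varepsilon\to0}\varepsilon^{\lambda^2/2}e^{\lambda h_\varepsilon(z)}dz\quad(0<\lambda<2),\qquad M_2=\lim_{\varepsilon\to0}\sqrt{\log(1/\varepsilon)}\,\varepsilon^2e^{2h_\varepsilon(z)}dz.\tag{1.2}$$
Let $c_0$ be Euler's constant plus $\frac32\log2$, and let $\Rightarrow$ denote convergence in law.

**Theorem 1.1.** *For every $0<\alpha<1$, as random measures on $\mathbb T^2$,*
$$n^{2\alpha-2}\sum_{x\in\mathcal L_n(\alpha)}\delta_{x/n}\Rightarrow e^{2\alpha c_0}M_{2\sqrt\alpha}.$$

For pairs there are three regimes.

**Theorem 1.2.** *Let $0<\alpha,\beta<1$.*

(i) *If $\beta<\beta_c$ and $\gamma=2\sqrt\alpha/(2-\beta)$, then*
$$n^{-\rho}\mathcal N_n\Rightarrow\frac{2\pi e^{c_0\gamma^2}}{2-\gamma^2}M_{2\gamma}(\mathbb T^2).$$

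(ii) *If $\beta=\beta_c$, then*
$$(\log n)^{1/2}n^{-\rho}\mathcal N_n\Rightarrow2\pi e^{c_0}\sqrt{\frac{\beta}{(1-\beta)(2-\beta)}}\;M_2(\mathbb T^2).$$

(iii) *If $\beta>\beta_c$ and $\gamma=2-\beta_c/\beta$, then for some $C(\alpha,\beta)\in(0,\infty)$,*
$$(\log n)^{3\gamma/2}n^{-\rho}\mathcal N_n\Rightarrow C(\alpha,\beta)\,M_2(\mathbb T^2)^\gamma S,$$
*where $S$ is independent of $h$ and $\mathbb Ee^{-tS}=\exp(-t^{1/\gamma})$.*

Both theorems are cases of one statement. Fix $j\ge1$, and let $\mathcal X$ be the set of ordered $j$-tuples $\mathbf x$ of distinct sites whose mutual distances are at most $n^\beta$. Let $\gamma\in(0,2)$ be the solution of
$$\beta\gamma+(1-\beta)\min(j\gamma,2)=2\sqrt\alpha.\tag{1.3}$$
Put $\lambda=j\gamma$, $\lambda_*=\min(\lambda,2)$, $\theta=\lambda_*/\lambda$ and $\tau=j(1-\beta)/\beta$. Let $\sigma$ equal $0$, $1/2$ or $3\lambda/4$ according as $\lambda<2$, $\lambda=2$ or $\lambda>2$, and set
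$$\rho_j=j\beta\Big(2-\frac{\gamma^2}2\Big)+(1-\beta)\Big(2-\frac{\lambda_*^2}2\Big),\qquad b_n=\frac{n^{\rho_j}}{((1-\beta)\log n)^{\sigma}}.$$
If $\lambda\le2$, let $\Pi=M_\lambda$. If $\lambda>2$, let $\Pi=\sum_ia_i\delta_{z_i}$, where, given $h$, the points $(z_i,a_i)$ form a Poisson process on $\mathbb T^2\times(0,\infty)$ with intensity $M_2(dz)\,a^{-1-\theta}da$.

**Theorem 1.3.** *For all $0<\alpha,\beta<1$ and $j\ge1$ there is $C_*\in(0,\infty)$ such that*
$$\mu_n:=b_n^{-1}\sum_{\mathbf x\in\mathcal X\cap\mathcal L_n(\alpha)^j}\delta_{x_1/n}\Rightarrow C_*\Pi.$$
*If $\lambda\le2$, then $C_*=e^{c_0j\gamma^2/2}(1+\tau)^{-\sigma}J_j$. Here $J_1=1$ and, with $y_1=0$,*
$$J_j=\int_{(\mathbb R^2)^{j-1}}\prod_{i<l}\frac{\mathbf 1\{|y_i-y_l|\le1\}}{|y_i-y_l|^{\gamma^2}}\,dy_2\cdots dy_j.$$

By concavity, $\rho_j$ is the maximum of $j\beta(2-g^2/2)+(1-\beta)(2-t^2/2)$ subject to $t\le2$ and $\beta g+(1-\beta)t=2\sqrt\alpha$. The maximizer has $g=\gamma<2$, so
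$$2-2\alpha=\rho_1<\rho_2<\rho_3<\cdots.\tag{1.4}$$
In particular, the pairs $x=y$ are negligible in $\mathcal N_n$. Since $\rho_2=\rho$ and $J_2=2\pi/(2-\gamma^2)$, Theorem 1.3 implies Theorems 1.1 and 1.2.

The picture behind (1.3) is as follows. As one zooms in on a late point, the square root of the suitably normalized occupation density falls from $2\sqrt\alpha\log n$ to $0$. Below the scale $n^\beta$ each point of a tuple pays for its own descent, while above it the $j$ points share the cost. The slope on the large scales is therefore $j$ times the slope $\gamma$ on the small ones, unless this exceeds $2$, the steepest slope found on the torus. In that case only the extreme discs of radius $n^\beta$ contribute, as in the frozen phase of multiplicative chaos [6, 19].

We first prove a Gaussian version of Theorem 1.3 and then transfer it by the Ray–Knight isomorphism. The isomorphism adds the square of an independent field to the occupation field, and the effect of this noise must be undone. That strategy comes from [1, 2]. The noise also shifts the observation time by a gamma variable, and the inversion of such a time average appears in [23]. In our problem the noise moreover multiplies each cluster by its own random factor, correlated with the time shift. We undo both effects together, using the fact that the time shift and the logarithms of these factors are Gaussian quadratic forms.

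*Organization.* Section 2 collects known results on the free field. Sections 3 and 4 prove the Gaussian theorem. Section 5 derives an equation for the limit points of the random walk measures, and Section 6 solves it. Section 7 passes to a deterministic time and completes the proof of Theorem 1.3. Section 8 lists some remaining questions.

## 2. Gaussian preliminaries

**Convention.** The parameters $\alpha,\beta,j$ are fixed, and so is an auxiliary parameter $\kappa\ge1$ until Section 7. We write
$$L=\log n,\qquad r=n^\beta,\qquad u=2\sqrt\alpha L,\qquad R=\lceil r\rceil,\qquad N=\lfloor n/R\rfloor.$$
By (1.3), $u=\gamma\log R+\lambda_*\log N+o(1)$. Constants $c,C$ do not depend on $n$. The total mass of a measure $\mu$ is $|\mu|$, and $\overline g$ is the average of $g$ over the torus. When we discuss the convergence of a measure on $\mathcal X$, or integrate a function on $\mathbb T^2$ against it, we mean its image under $\mathbf x\mapsto x_1/n$.

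For the standard facts below see [3, 4, 17]. The discrete free field $h^V$ vanishes off $V$ and has density proportional to $\exp(-\frac1{4\pi}\sum_{\rm edges}(\nabla g)^2)$. Its covariance is $\pi/2$ times the Green function. Its projections on subspaces that are orthogonal for the Dirichlet form are independent. We write $\mathsf a$ for $\pi/2$ times the potential kernel, so that $\mathsf a(0)=0$ and $\mathsf a(x)=\log|x|+c_0+O(|x|^{-2})$.

For an open square or triangle $U$, let $h^U$ be the continuum Dirichlet field. Its covariance is $-\log|z-z'|+H_U(z,z')$, with $H_U$ continuous. Put $U_k=\{x\in\mathbb Z^2:d_\infty(x/k,U^c)>1/k\}$. Uniformly for $x/k,y/k$ in compact subsets of $U$,
$$\operatorname{Cov}(h^{U_k}(x),h^{U_k}(y))=\log k+c_0-\mathsf a(x-y)+H_U(x/k,y/k)+o(1).\tag{2.1}$$
The same holds for subsets of $U_k$ which, after rescaling, exhaust $U$. The zero-average field $h_n$ on $\mathbb Z_n^2$ satisfies
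$$\operatorname{Cov}(h_n(x),h_n(y))=\log\frac n{1+d(x,y)}+O(1).\tag{2.2}$$
These fields converge to $h^U$ and $h$ when tested against smooth functions. By the gradient estimate, centered Gaussian fields that are discrete harmonic and have locally bounded variance are tight, after rescaling, for locally uniform convergence.

Formula (1.2) defines $M_\lambda[g]$, and hence $\Pi[g]$, whenever $g$ is locally a Dirichlet field plus a continuous function. Almost surely $M_\lambda[g]$ has no atoms and charges every open set. For continuous $\psi$, the measures $\Pi[g+\psi]$ and $e^{\lambda\psi}\Pi[g]$ have the same law given $g$.

Suppose that a centered Gaussian field $g$ on a lattice box of side $k$ has covariance at most $\log\frac k{1+|x-y|}+C+s$, where $s\ge0$. Kahane's inequality and the moment bounds for subcritical chaos give, for $1<p<4/\gamma^2$,
$$\mathbb E\Big(k^{-2}\sum_xe^{\gamma g(x)-\frac{\gamma^2}2\operatorname{Var}g(x)}\Big)^p\le C'e^{\gamma^2p(p-1)s/2}.\tag{2.3}$$

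We need three deeper results. Let $D=(0,1)^2$, $\varphi=h^{D_N}$ and $m_N=2\log N-\frac34\log\log N$.

**(F1)** [7, Theorems 2.1 and 2.5, Corollary 2.2]. Put $K(a)=R^2(2\pi\log R)^{-1/2}e^{-a^2/(2\log R)}$. If $a/\log R\to\gamma$, then vaguely on $U\times\mathbb R$,
$$K(a)^{-1}\sum_{x\in U_R}\delta_{(x/R,\;h^{U_R}(x)-a)}\Rightarrow e^{c_0\gamma^2/2}M_\gamma[h^U]\otimes e^{-\gamma t}dt.$$
The constant is fixed by the convergence of first moments.

**(F2)** [6, Theorem 2.1], [8, Theorem 2.9]; see also [5]. Consider the points $(v/N,\varphi(v)-m_N,\varphi(v)-\varphi(v+\cdot))$, where $v$ runs over the vertices at which $\varphi$ is maximal within distance $\sqrt N$. On every set of heights bounded below, they converge in law to a Cox process with intensity $\bar cM_2[h^D]\otimes e^{-2t}dt\otimes\nu$. Here $\bar c>0$, and $\nu$ is a deterministic probability measure on $[0,\infty)^{\mathbb Z^2}$.

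**(F3)** For each $s>2$, the sums $\sum_ve^{s(\varphi(v)-m_N)}$ are tight [6, Section 2.3]. For each $B$, the probability that two vertices with $\varphi>m_N-B$ are at a distance in $(k,N/k)$ tends to $0$ as $N\to\infty$ and then $k\to\infty$ [15, Theorem 1.1].

Finally, define
$$Z_v=(\log N)^\sigma N^{\lambda_*^2/2-2}e^{\lambda(\varphi(v)-\lambda_*\log N)},\qquad t_v=\frac{\varphi(v)-\lambda_*\log N}{\sqrt{\log N}}.$$
When $\lambda>2$ we have $Z_v=e^{\lambda(\varphi(v)-m_N)}$.

**Lemma 2.1.** *If $\lambda\le2$, then vaguely on $D\times[-\infty,\infty]$,*
$$\sum_vZ_v\delta_{(v/N,t_v)}\Rightarrow e^{c_0\lambda^2/2}M_\lambda[h^D]\otimes\varpi.$$
*Here $\varpi$ is the standard normal law if $\lambda<2$, and $\varpi(dt)=|t|e^{-t^2/2}\mathbf 1_{t<0}\,dt$ if $\lambda=2$.*

*Proof.* For $\lambda=2$ this is [5, Theorem 2.1], written in our normalization.

Let $\lambda<2$. Cut every unit square of $\mathbb Z^2$ along the same diagonal, and let $\mathcal I$ denote piecewise linear interpolation on the resulting triangles. The Dirichlet integral of $\mathcal Ig$ equals the discrete energy of $g$. As in [22], we may thus realize $\mathcal I\varphi(N\cdot)$ as an orthogonal projection of $h^D$. These projections converge strongly to the identity.

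Fix $s\in\mathbb R$ and put $\lambda_N=\lambda+s/\sqrt{\log N}$. Shamov's theorem [21, Theorem 25] says that normalized exponentials of linear functionals of a fixed Gaussian field converge in $L^1$ to the limiting chaos under three conditions: the functionals converge in measure on each Cameron–Martin vector, their covariances converge in measure, and the masses are uniformly integrable. By (2.1) and (2.3), it applies to $\lambda_N\varphi(\lfloor Nz\rfloor)$ on compact subsets of $D$. Since
$$Z_ve^{st_v}=e^{s^2/2}N^{-2}e^{\lambda_N\varphi(v)-\frac12\lambda_N^2\log N},$$
we get $\sum_vZ_ve^{st_v}f(v/N)\to e^{s^2/2}e^{c_0\lambda^2/2}M_\lambda[h^D](f)$ in probability, for all $f\in C_c(D)$. This convergence of Laplace transforms proves the lemma. □

## 3. Tuples of high points of the free field

Let $\mathsf k(t)=\sqrt{\kappa/2\pi}\,e^{-\kappa t^2/2}$. To a function $g$ on $\mathbb Z_n^2$ we associate the measure on $\mathcal X$ with weights
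$$\Gamma_n[g](\mathbf x)=b_n^{-1}\prod_{i=1}^j\sqrt{2\pi\beta L}\;\mathsf k(g(x_i)-u).$$

Let $\mathcal B^k_\varepsilon$ be the set of configurations in $\mathcal X^k$ in which two of the $jk$ entries are at a distance in $[0,\varepsilon r)\cup(r/\varepsilon,\varepsilon n)$, or some entry is within $\varepsilon n$ of $0$. We call a sequence of random measures $\Gamma_n$ on $\mathcal X$ *clustered* if $\Gamma_n^{\otimes2}(\mathcal B^2_\varepsilon)\to0$ in probability as $n\to\infty$ and then $\varepsilon\to0$.

**Proposition 3.1.** *There is $\widetilde C\in(0,\infty)$, not depending on $\kappa$, with the following property. Put $\widetilde C_\kappa=\widetilde Ce^{j\gamma^2/(2\kappa)}$, and let $s$ be an independent variable with a density $\chi\in C_c(\mathbb R)$. Then $\Gamma_n[h_n-s]$ is clustered and converges in law to $\widetilde C_\kappa e^{-\lambda s}\Pi$. If $\lambda\le2$, then*
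$$\widetilde C=e^{c_0j\gamma^2/2}(1+\tau)^{-1/2-\sigma}J_j.\tag{3.1}$$

We deduce this from a statement about the box $V=(R,(N-1)R)^2\cap\mathbb Z^2$, viewed as a subset of $\mathbb Z_n^2$. Its proof is deferred to Section 4.

**Proposition 3.2.** *Let $\psi$ be continuous on $D$, and let $\psi_n$ be deterministic functions with $\psi_n(x)-\psi(x/n)\to0$ locally uniformly in $D$. Then $\Gamma_n[h^V+\psi_n]\Rightarrow\widetilde C_\kappa\Pi[h^D+\psi]$ vaguely on $D$. The restriction of this measure to the tuples with $x_1/n$ in a fixed compact subset of $D$ is clustered.*

*Proof of Proposition 3.1.* The Markov property of the pinned field $h_n-h_n(0)$ gives
$$h_n=h^V-\overline{h^V}+\psi_n,$$
where $\psi_n$ is harmonic in $V$ and independent of $h^V$. By (2.1) and (2.2), its variance is locally bounded. Along subsequences we may therefore assume that $\psi_n\to\psi$ locally uniformly, almost surely. Then $h^D-\overline{h^D}+\psi$ has the law of $h$ restricted to $D$.

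Condition on the $\psi_n$. Tilting the law of $h^V$ by $\exp(t\overline{h^V})$ adds to $h^V$ the deterministic function $t\operatorname{Cov}(\overline{h^V},h^V(\cdot))$, which converges locally uniformly to its continuum analogue. Proposition 3.2 applies under every such tilt. Its convergence therefore holds jointly with $\overline{h^V}\Rightarrow\overline{h^D}$. For bounded $\Psi$,
$$\mathbb E\Psi(\Gamma_n[h_n-s])=\int\mathbb E\big[\chi(s'-\overline{h^V})\,\Psi(\Gamma_n[h^V+\psi_n-s'])\big]\,ds'.$$
Dominated convergence now gives both assertions on compact subsets of $D$.

The law of $\Gamma_n[h_n-s]$ is invariant under lattice translations, and finitely many translates of a compact subset of $D$ cover $\mathbb T^2$. So the total mass is tight. Every limit point is translation invariant in law, and hence gives no mass to $\mathbb T^2\setminus D$. Thus the mass outside a large compact subset of $D$ is small in probability, which completes the proof. □

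The rest of this section prepares the proof of Proposition 3.2. All vertices $v$ below have $v/N$ in a fixed compact set $\Omega\subset D$. The map $g\mapsto\mathcal Ig(\cdot/R)$ preserves the discrete energy, so
$$h^V(x)=\mathcal I\varphi(x/R)+W(x),$$
where $\varphi=h^{D_N}$ and $W$ are independent. Let $A(y,y')$ be obtained from $\mathsf a(v-v')$ by applying $\mathcal I$ in both variables. Subtracting two instances of (2.1) gives, uniformly away from the boundary,
$$\operatorname{Cov}(W(x),W(x'))=\log R-\mathsf a(x-x')+A(x/R,x'/R)+o(1).\tag{3.2}$$
The function $A$ is continuous and invariant under simultaneous integer shifts. Moreover, $A(y,y')-\log|y-y'|-c_0\to0$ as $|y-y'|\to\infty$.

A function supported in the interior of one triangle of the triangulation dilated by $R$ is orthogonal to every $\mathcal Ig(\cdot/R)$. Hence $W$ has the usual Markov property inside these triangles.

**Lemma 3.3.** *For $1<p<4/\gamma^2$ and any deterministic function $g$ on $R(v+[-1,2]^2)$,*
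$$\Big\|K(\gamma\log R)^{-1}\sum_{x\in R(v+[-1,2]^2)}\mathsf k\big(W(x)+g(x)-\gamma\log R\big)\Big\|_p\le Ce^{\gamma\max g}.$$

*Proof.* For a set $B$ of sites, let $Y_B$ be its contribution to the normalized sum, divided by $e^{\gamma\max g}$. Let $E_B=R^{-2}\sum_{x\in B}e^{\gamma W(x)-\frac{\gamma^2}2\operatorname{Var}W(x)}$. Since $\mathsf k(t)\le Ce^{\gamma t}$, we have $Y_B\le C\sqrt{\log R}\,E_B$. By (2.3) and (3.2), the $E_B$ are bounded in $L^{p'}$ for all $p'<4/\gamma^2$. We must remove the factor $\sqrt{\log R}$.

Tile the square by boxes of side $\lfloor R^{1/2}\rfloor$, and keep those that lie in a single triangle. The *core* of a kept box consists of its sites at distance at least $R^{1/4}$ from its boundary. The set $B_0$ of sites in no core has $\mathbb EE_{B_0}=O(R^{-1/4})$. Interpolation between $L^1$ and $L^{p'}$, with $p'>p$, gives $\|Y_{B_0}\|_p\to0$.

Write $W$ as the sum of independent free fields in the interiors of the kept boxes and an independent remainder. Let $\mathcal F$ be generated by the remainder. Given $\mathcal F$, the variables $Y_B$ attached to the cores are independent, and $W(x)$ has variance at least $c\log R$ on each core. Since $e^{-\gamma t}\mathsf k(t)$ is integrable, tilting shows that any normal variable $G$ satisfies
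$$\mathbb E\mathsf k(G)\le C(\operatorname{Var}G)^{-1/2}\,\mathbb Ee^{\gamma G}.$$
Therefore $\mathbb E[Y_B|\mathcal F]\le C\,\mathbb E[E_B|\mathcal F]$. Rosenthal's inequality for nonnegative summands and Jensen's inequality yield
$$\mathbb E\Big(\sum_{\rm cores}Y_B\Big)^p\le C\,\mathbb E\Big(\sum_{\rm cores}E_B\Big)^p+C(\log R)^{p/2}\sum_{\rm cores}\mathbb EE_B^p.$$
The first term is bounded. By (2.3) with $s=\frac12\log R$, the last sum is $O(R^{-(p-1)(1-\gamma^2p/4)})$. □

**Lemma 3.4.** *There is a random Radon measure $\mathsf M$ on $\mathbb R^2$ with the following property. If $a/\log R\to\gamma$, and $\omega_n\to\omega$ locally uniformly with $\omega$ continuous, then for any sequence of vertices $v$, vaguely,*
$$\Lambda_v:=K(a)^{-1}\sum_x\mathsf k\big(W(x)+\omega_n(x/R-v)-a\big)\,\delta_{x/R-v}\Rightarrow e^{\gamma\omega}\mathsf M.$$
*For finitely many vertices whose mutual distances diverge, each with its own $a$ and $\omega_n$, the convergence is joint, with independent copies of $\mathsf M$. The law of $e^{-\gamma^2/(2\kappa)}\mathsf M$ does not depend on $\kappa$, and $\mathbb E\mathsf M^{\otimes j}$ has density*
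$$\mathsf m(\mathbf y)=\exp\Big(\frac{j\gamma^2}{2\kappa}+\frac{\gamma^2}2\sum_{i,l}A(y_i,y_l)\Big)\prod_{i<l}\big(e^{c_0}|y_i-y_l|\big)^{-\gamma^2}.\tag{3.3}$$

*Proof.* Decompose $W=\zeta_n+\sum_Uh^{U_R}$ into independent fields, where $U$ runs over the open triangles. The field $\zeta_n$ is harmonic in each $U_R$. After centering at $v$ and rescaling, its covariance converges locally uniformly on the union of the triangles, by (2.1) and (3.2). Hence $\zeta_n$ converges there in law, locally uniformly, to a continuous Gaussian field $\zeta$. The field $W_\infty=\zeta+\sum_Uh^U$ has covariance
$$-\log|y-y'|-c_0+A(y,y').$$
By (3.2), the limits around vertices whose distances diverge are independent.

Condition on $\zeta_n$ and apply (F1) in each triangle. Since $\int\mathsf k(t+b)e^{-\gamma t}dt=e^{\gamma b+\gamma^2/(2\kappa)}$, this gives the stated limit with
$$\mathsf M=e^{\gamma^2/(2\kappa)+c_0\gamma^2/2}M_\gamma[W_\infty].$$
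To apply (F1) we must discard the sites near the edges of the triangles, and those where $|W(x)-a|$ is large. Both are negligible in mean, because the density of $W(x)-a$ at $t$ is at most $CR^{-2}K(a)e^{C|t|}$. Finally, (3.3) is the usual formula for the moment measures of a subcritical chaos. □

Note that $\mathsf M$ has no atoms. By (3.3), $\mathsf M^{\otimes j}$ almost surely does not charge a given Lebesgue null set.

Let $T_v$ be the mass that $\Gamma_n[h^V+\psi_n]$ gives to the tuples with $\lfloor x_1/R\rfloor=v$. Let $Z_v^*$ be the maximum of $Z_{v+e}$ over $e\in\{-1,0,1,2\}^2$. All entries of these tuples lie in $R(v+[-1,2]^2)$, so Lemma 3.3 gives
$$\mathbb E[T_v^p\,|\,\varphi]\le C(Z_v^*)^p\qquad\text{for }0<p<4/(j\gamma^2).\tag{3.4}$$
This range extends beyond $2/\lambda$, since $\gamma<2$.

Put $\omega_v(y)=\mathcal I\varphi(v+y)-\varphi(v)$. In Lemma 3.4 take $a=u-\varphi(v)-\psi(v/N)$, and let $\omega_n$ be $\omega_v$ plus the vanishing error $\psi_n-\psi(v/N)$. Expanding $K(a)$ gives, uniformly for bounded $t_v$,
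$$T_v=(1+o(1))\,Z_v\,e^{\lambda\psi(v/N)-\tau t_v^2/2}\,\Lambda_v^{\otimes j}(\mathcal D_n).\tag{3.5}$$
Here $\mathcal D_n$ consists of the tuples of distinct points with $y_1\in[0,1)^2$ and diameter at most $r/R$. In the limit it may be replaced by $\mathcal D=\{\mathbf y:y_1\in[0,1)^2,\ \operatorname{diam}\mathbf y\le1\}$.

## 4. The diffuse and frozen phases

This section proves Proposition 3.2. When $\lambda\le2$ many vertices contribute to the sum of the $T_v$, and we need a law of large numbers for the increments of $\varphi$ around them. Let $Z=\sum_{v/N\in\Omega}Z_v$, and consider
$$Y_v=\sum_{e\in\{-1,0,1,2\}^2}c_e\,(\varphi(v+e)-\varphi(v)).$$
By (2.1), $\exp(\frac12\operatorname{Var}(\lambda\varphi(v)+Y_v)-\frac12\operatorname{Var}(\lambda\varphi(v)))$ converges, uniformly in $v$, to a constant $C_Y$.

**Lemma 4.1.** *Let $\lambda\le2$, and let $f$ be bounded and uniformly continuous on $\Omega\times\mathbb R$. Uniformly over bounded coefficients $c_e$,*
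$$\mathbb E\Big[e^{-Z}\Big(\sum_{v/N\in\Omega}Z_vf(v/N,t_v)\,(e^{Y_v}/C_Y-1)\Big)^2\Big]\to0.$$

*Proof.* By (2.1), both $\operatorname{Cov}(Y_v,\varphi(w))$ and $\operatorname{Cov}(Y_v,Y_w)$ are $O(\delta_{vw})$, where $\delta_{vw}=(1+|v-w|)^{-1}+o(1)$. Put $\mathcal E=\max_v\sum_w\delta_{vw}Z_w$, so that $\mathcal E\le CZ$. By Lemma 2.1, $Z$ is tight, and $\max_vZ_v\to0$ in probability because the limit has no atoms. Hence $\mathcal E\to0$ in probability.

Write $f_v=f(v/N,t_v)$. Expanding the square gives the alternating sum, over $\iota,\iota'\in\{0,1\}$, of
$$S_{\iota\iota'}=C_Y^{-\iota-\iota'}\sum_{v,v'}\mathbb E\big[Z_vZ_{v'}f_vf_{v'}e^{-Z}e^{\iota Y_v+\iota'Y_{v'}}\big].$$
Remove the last exponential by the Cameron–Martin formula. This shifts $\varphi(w)$ by $O(\delta_{vw}+\delta_{v'w})$, with three effects:

- The normalizing constant, together with the change in $Z_vZ_{v'}$, gives the factor $C_Y^{\iota+\iota'}(1+O(\delta_{vv'}))$.
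- The product $f_vf_{v'}$ changes by $o(1)$.
- The sum $Z$ changes by $O(\mathcal E)$ and remains at least $cZ$.

Consequently $|S_{\iota\iota'}-S_{00}|\le C\,\mathbb E[(Z+Z^2)\mathcal Ee^{-cZ}]+o(1)$. This tends to $0$ by bounded convergence. □

*Proof of Proposition 3.2 for $\lambda\le2$.* Let $f$ be continuous and supported in the interior of $\Omega$. It suffices to find the limit of $\sum_vf(v/N)T_v$.

Let $O_v=\max_{[-1,2]^2}|\omega_v|$, and call $v$ *regular* if $O_v\le B$ and $|t_v|\le B$. Lemma 4.1 shows that $\sum_vZ_ve^{2\lambda O_v}$ is tight. We have $Z^*_v\le Z_ve^{\lambda O_v}$. By Lemma 2.1 and the Cauchy–Schwarz inequality, the sum of $Z_v^*$ over irregular vertices therefore tends to $0$ in probability as $n\to\infty$ and then $B\to\infty$. By (3.4) with $p=1$, so does the corresponding sum of $T_v$.

For regular $v$, the ratios $U_v=T_v/Z_v$ have bounded conditional moments of some order $p>1$, by (3.4). The parameters $(v/N,t_v,\omega_v|_{[-1,2]^2})$ range over a compact set. Arguing along subsequences, we obtain from (3.5) and Lemma 3.4 that $\int_{\mathcal D}\mathsf m<\infty$ and that, uniformly over regular $v$,
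$$\mathbb E[U_v|\varphi]=e^{\lambda\psi(v/N)-\tau t_v^2/2}\int_{\mathcal D}e^{\gamma\sum_i\omega_v(y_i)}\mathsf m(\mathbf y)\,d\mathbf y+o(1).\tag{4.1}$$

In the same way, for each $B'$, the conditional covariance of $U_v\wedge B'$ and $U_{v'}\wedge B'$ tends to $0$ uniformly as $n$ and $|v-v'|$ tend to infinity. For every $\varepsilon>0$ and all large $n$, the conditional variance of $\sum_{\rm regular}f(v/N)Z_v(U_v\wedge B')$ is thus at most $\varepsilon Z^2+C_\varepsilon Z\max_vZ_v$. The moment bound allows us to let $B'\to\infty$. So we may replace each $U_v$ by the main term of (4.1). We may then restore the irregular vertices, since $Z_v$ times this main term is at most $CZ_v^*$.

For $Y_v=\gamma\sum_i\omega_v(y_i)$ we have $\lambda\varphi(v)+Y_v=\gamma\sum_i\mathcal I\varphi(v+y_i)$. Hence (2.1) gives
$$C_Y=\exp\Big(-\frac{\gamma^2}2\sum_{i,l}A(y_i,y_l)\Big),$$
which cancels the corresponding factor in (3.3). Integrating Lemma 4.1 against $\mathsf m$ on $\mathcal D$, we find that
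$$\sum_vf(v/N)T_v-e^{j\gamma^2/(2\kappa)-c_0\gamma^2j(j-1)/2}J_j\sum_vZ_vf(v/N)e^{\lambda\psi(v/N)-\tau t_v^2/2}\to0$$
in probability. Now apply Lemma 2.1. Since $\int e^{-\tau t^2/2}\varpi(dt)=(1+\tau)^{-1/2-\sigma}$, we obtain the asserted limit, with the constant (3.1).

The same argument applies to the tuples having two entries within $\varepsilon r$ of each other. The integral $J_j$ is then restricted to a set that shrinks to a null set as $\varepsilon\to0$. Pairs of tuples within $\varepsilon n$ of each other have small mass because $M_\lambda$ has no atoms. So the measures are clustered. □

*Proof of Proposition 3.2 for $\lambda>2$.* Choose $2/\lambda<p'<p<\min(1,4/(j\gamma^2))$. By (3.4) and subadditivity,
$$\mathbb E\Big[\Big(\sum_{v:Z_v^*\le\delta}T_v\Big)^p\,\Big|\,\varphi\Big]\le C\delta^{p-p'}\sum_{v\in D_N}Z_v^{p'}.\tag{4.2}$$
The last sum is tight by (F3).

Let $\Gamma_n^{\delta,k}$ be the contribution of the vertices within distance $k$ of a local maximum $v$, in the sense of (F2), with $Z_v>\delta$. By (F3), these include all vertices with $Z^*>\delta$, with probability tending to $1$ as $n\to\infty$ and then $k\to\infty$. By (4.2), the mass over $\Omega$ omitted by $\Gamma_n^{\delta,k}$ tends to $0$ in probability as $n\to\infty$, $k\to\infty$ and $\delta\to0$, in this order.

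Let $(z_i,s_i,\omega^i)$ be the points of the Cox process in (F2), and let $\mathsf M_i$ be independent copies of $\mathsf M$. Put
$$\Xi_i=\int\mathbf 1\{\operatorname{diam}\mathbf y\le1\}\prod_{l=1}^je^{-\gamma\mathcal I\omega^i(y_l)}\,\mathsf M_i(dy_l)\in(0,\infty],$$
and let $\Xi_i^k$ be the same integral restricted to $|\lfloor y_1\rfloor|\le k$. We have $t_v\to0$ at the local maxima under consideration. Use Skorokhod's representation in (F2), condition on $\varphi$, and apply Lemma 3.4 at these maxima, as in (3.5). This gives
$$\Gamma_n^{\delta,k}\Rightarrow\sum_{i:\,e^{\lambda s_i}>\delta}e^{\lambda s_i+\lambda\psi(z_i)}\,\Xi_i^k\,\delta_{z_i}.$$

Together with (4.2), this shows that the full mass over $\Omega$ is tight. The increasing limit $\sum_ie^{\lambda s_i+\lambda\psi(z_i)}\Xi_i\delta_{z_i}$ is therefore locally finite, and it is the limit in law of $\Gamma_n[h^V+\psi_n]$. Given $h^D$, the points $(z_i,e^{\lambda s_i}\Xi_i)$ form a Poisson process with intensity
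$$\bar c\lambda^{-1}\,\mathbb E[\Xi_1^\theta]\,M_2[h^D](dz)\,a^{-1-\theta}da.$$
Local finiteness forces $\mathbb E\Xi_1^\theta<\infty$. The convergence follows, with $\widetilde C_\kappa=(\bar c\lambda^{-1}\mathbb E\Xi_1^\theta)^{1/\theta}$. By Lemma 3.4, this constant depends on $\kappa$ only through the factor $e^{j\gamma^2/(2\kappa)}$.

It remains to check that $\Gamma_n^{\delta,k}$ is clustered. Tuples attached to the same maximum are within $Ckr$ of each other. Distinct maxima have distinct limiting positions, because $M_2$ has no atoms. Configurations with two entries within $\varepsilon r$ have vanishing mass as $\varepsilon\to0$, because $\mathsf M$ has no atoms. □

## 5. From the free field to the walk

Define a $\sigma$-finite measure $\mathbf Q_n$ as follows. Give the integer $m\ge0$ the weight $\frac\pi{2u}\mathbf P(X_m=0)$. Given $m$, run the walk for $m$ steps, conditioned on $X_m=0$. Attach independent exponential variables of mean $\pi/2$ to the times $0,\dots,m$. Let $\mathsf n(x)$ be the number of visits to $x$, and $\ell(x)$ the sum of the variables attached to these visits. Finally, take an independent copy of $h_n$, and put
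$$\phi=h_n-h_n(0),\qquad\xi^{(n)}=\frac{h_n(0)}{\sqrt L},\qquad s=\frac{\pi m/n^2-u^2}{2u}.$$

The walk mixes, up to parity, in $O(n^2)$ steps. So the distribution of $s$ converges vaguely to Lebesgue measure. It gives uniformly bounded mass to unit intervals, since $\mathbf P(X_m=0)\le C/n^2+C/(m+1)$. Below, tightness and convergence under $\mathbf Q_n$ refer to its restriction to $\{s\in I\}$, for every bounded interval $I$.

With $q=(1+\pi\kappa/2)^{-1}$, define two measures on $\mathcal X$ by
$$\mu^\kappa(\mathbf x)=b_n^{-1}\prod_iq^{\mathsf n(x_i)},\qquad\widetilde\mu(\mathbf x)=b_n^{-1}\prod_i\sqrt{\kappa\beta L}\,e^{-\kappa(\ell(x_i)+\phi(x_i)^2/2)}.$$
For $C>0$, let $\mathbf R_C(ds,d\mu)=ds\,\mathbf P(Ce^{-\lambda s}\Pi\in d\mu)$. Put
$$c_1=(1+\theta\tau)^{1/(2\theta)},\qquad C_*=c_1\widetilde C.$$
By (3.1), this agrees with the value of $C_*$ in Theorem 1.3. This section and the next prove the following.

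**Proposition 5.1.** *The distribution of $(s,\mu^\kappa)$ under $\mathbf Q_n$ converges to $\mathbf R_{c_1\widetilde C_\kappa}$.*

We start with the isomorphism.

**Lemma 5.2.** *For $\chi\in C_c(\mathbb R)$ and uniformly bounded functionals $\Psi_n$,*
$$\mathbf Q_n\Big[\chi\Big(s+\frac{(\xi^{(n)})^2}{4\sqrt\alpha}\Big)\Psi_n(\widetilde\mu)\Big]-\int\chi(s)\,\mathbb E\Psi_n(\Gamma_n[h_n-s])\,ds\to0.$$
*In particular, $\widetilde\mu$ is tight and clustered.*

*Proof.* Consider the continuous-time walk with the above holding times, stopped when it has spent time $y^2/2$ at $0$. The Ray–Knight theorem of [16] says that its occupation field plus $\phi^2/2$ has the law of $(y-\phi)^2/2$. Integrate this identity against $y\,dy/u$ on $(0,\infty)$.

On the side of the walk we get an integral over all instants spent at $0$. For an exponential variable $\mathbf e$ of mean $\pi/2$ we have $\mathbb E\int_0^{\mathbf e}G(t)dt=\frac\pi2\mathbb EG(\mathbf e)$, so this is an integral against $\mathbf Q_n$. On the Gaussian side substitute $y=u+s-h_n(0)$. For $F\ge0$ we obtain
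$$\mathbf Q_n[F(\ell+\phi^2/2)]=\int\mathbb E\Big[\frac{(u+s-h_n(0))_+}u\,F\big((h_n-u-s)^2/2\big)\Big]ds.\tag{5.1}$$
The map that sends $\ell+\phi^2/2$ to $\widetilde\mu$ sends $(h_n-u-s)^2/2$ to $\Gamma_n[h_n-s]$. Take $F(\Upsilon)$ to be $\Psi_n$ of the image of $\Upsilon$ under this map, multiplied by $\chi(\hat s)$, where
$$\hat s=\frac{2\overline\Upsilon-\operatorname{Var}h_n(0)-u^2}{2u}.$$

By (2.2), $\overline{h_n^2}-\operatorname{Var}h_n(0)$ has bounded variance. It is a centered Gaussian quadratic form, so all its moments are bounded. On the left of (5.1) we therefore have
$$\hat s=s+\frac{(\xi^{(n)})^2}{4\sqrt\alpha}+\epsilon_n,\qquad\mathbb E[\epsilon_n^4|m]\le CL^{-4}(1+|s|)^2.$$
For large $|s|$, the conditional probability that $\chi(\hat s)\ne0$ is thus $O(s^{-2})$. So large $|s|$ can be ignored, and then so can $\epsilon_n$.

On the right of (5.1) we have $\hat s=s+s^2/(2u)+\epsilon_n'$, with $\|\epsilon_n'\|_p\le C_p/L$ for all $p$. The region $s<-3u/2$ has total weight $o(1)$. Elsewhere $|s+s^2/(2u)|\ge|s|/4$, so large $|s|$ can again be ignored. For bounded $s$ the weight tends to $1$ in $L^1$, and $\hat s-s\to0$. This proves the first assertion. The second follows from Proposition 3.1 and the tightness of $\xi^{(n)}$. □

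**Lemma 5.3.** *Under $\mathbf Q_n$, the measures $\mu=\mu^\kappa$ are tight and clustered.*

*Proof.* We use induction on $j$. By (1.4) we can fix $\eta\in(0,\beta)$ with $2\eta<\rho_j/j$ and, if $j\ge2$, with $2\eta<\rho_j-\rho_{j-1}$. Call a configuration in $\mathcal X^k$ *separated* if its entries are at distance at least $n^\eta$ from each other and from $0$. Let $\mu'$ and $\widetilde\mu'$ be the restrictions of $\mu$ and $\widetilde\mu$ to separated tuples.

For a separated configuration, let $\Sigma$ be the covariance matrix of $\phi$ at its entries. Then
$$\mathbb E\Big[\prod_{l=1}^k\widetilde\mu(\mathbf x^l)\,\Big|\,X\Big]=\det\Big(\frac{\kappa^{-1}\mathrm{Id}+\Sigma}{\beta L}\Big)^{-1/2}\prod_{l=1}^k\mu(\mathbf x^l).\tag{5.2}$$
The eigenvalues of $\Sigma$ are at most $CL$. They are at least $cL$, by the Markov property in the discs of radius $n^\eta/3$ around the entries. So the determinant is bounded away from $0$ and $\infty$.

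To handle the other configurations, let $S_*=\max_x\sum_{y:d(x,y)\le r}q^{\mathsf n(y)}$. If a set of diameter at most $r$ has total weight $S$, its $j$-tuples of distinct sites have total weight at least $(S-j)_+^j$. Hence $S_*^j\le C(1+b_n|\mu|)$.

Fix $\mathbf x^1,\dots,\mathbf x^{l-1}$, and consider the tuples $\mathbf x^l$ that have an entry within $n^\eta$ of $0$ or of an earlier entry. Sum $b_n^{-1}\prod q^{\mathsf n(x)}$ over these tuples, taking the product only over entries that have not occurred before. The result is at most
$$Cb_n^{-1}n^{2\eta}(S_*+jk)^{j-1}\le Cn^{-c}(1+|\mu|).\tag{5.3}$$
A repeated site $x$ contributes at most $q^{\mathsf n(x)}$ to the conditional expectation in (5.2), and the factors $\sqrt{\kappa\beta L}$ contribute a power of $L$. Summing over the tuples one at a time, we get
$$\mu'^{\otimes k}(\text{not separated})+\mathbb E[\widetilde\mu'^{\otimes k}(\text{not separated})|X]\le Cn^{-c}(1+|\mu|)^k.\tag{5.4}$$

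Next, deleting one of two entries within $n^\eta$ of each other leaves a $(j-1)$-tuple. By the induction hypothesis and the choice of $\eta$, tuples with two such entries have vanishing $\mu$-mass. Together with (5.3), this gives
$$|\mu-\mu'|/(1+|\mu|)\to0\quad\text{in probability}.\tag{5.5}$$

Let $\mathcal A\subset\mathcal X^k$ and $\delta>0$. By (5.2), (5.4) and the Paley–Zygmund inequality, for all $n\ge n_0(\delta)$,
$$\mathbf P\big(\widetilde\mu'^{\otimes k}(\mathcal A)\ge c\,\mu'^{\otimes k}(\mathcal A)\,\big|\,X\big)\ge c\quad\text{whenever}\quad\mu'^{\otimes k}(\mathcal A)\ge\delta(1+|\mu|)^k.$$
Here $c$ does not depend on $\mathcal A$ or $\delta$. Taking $\mathcal A=\mathcal X$, we deduce the tightness of $\mu$ from (5.5) and the tightness of $\widetilde\mu$. Taking $\mathcal A=\mathcal B_\varepsilon^2$, we then deduce that $\mu$ is clustered from the same property of $\widetilde\mu$. □

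We can now describe the effect of $\phi$. Let $\xi_0,\xi_1,\dots$ be independent standard normal variables, and put
$$w_i=\exp\Big(-\frac j{2\beta}\big(\sqrt{1-\beta}\,\xi_i-\xi_0\big)^2\Big),\qquad\bar w_p=\mathbb E[w_1^p\,|\,\xi_0].$$
For a finite measure $\mu$ on $\mathbb T^2$ with diffuse part $\mu_{\rm d}$ and atomic part $\sum_ia_i\delta_{z_i}$, set
$$\mathcal W\mu=\bar w_1\mu_{\rm d}+\sum_iw_ia_i\delta_{z_i}.$$
Let $\mathcal K$ be the Markov kernel that sends $(s,\mu)$ to $(s+\xi_0^2/(4\sqrt\alpha),\mathcal W\mu)$.

**Lemma 5.4.** *Every limit point $\mathbf Q$ of the distributions of $(s,\mu^\kappa)$ satisfies $\mathcal K\mathbf Q=\mathbf R_{\widetilde C_\kappa}$.*

*Proof.* Restrict $s$ to a bounded interval. By Lemma 5.3 and Skorokhod's theorem, we may assume along a subsequence that, almost surely, $s$ converges, $\mu^\kappa$ converges to some $\mu$, and each $(\mu^\kappa)^{\otimes2}(\mathcal B^2_{1/i})$ converges. The last limits decrease to $0$ as $i\to\infty$. It follows that $\mathcal B_\varepsilon^k$ has negligible mass for every $k$, as $n\to\infty$ and then $\varepsilon\to0$. We claim that for continuous $f$ and real $t$,
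$$\mathbb E[e^{it\xi^{(n)}}\widetilde\mu'(f)^k\,|\,X]\to\mathbb E[e^{it\xi_0}(\mathcal W\mu(f))^k\,|\,\mu].\tag{5.6}$$

By (5.2) and (5.4), we need only consider configurations outside $\mathcal B^k_\varepsilon$. Their tuples split into classes. Distances between entries are of order $r$ within a class, and of order $n$ between classes and to $0$. Let $i(x)$ be the class of the entry $x$. By (2.2), the covariance matrix of $(\xi^{(n)},(\phi(x)/\sqrt L)_x)$ converges uniformly to the nondegenerate covariance matrix of
$$\big(\xi_0,\ (\sqrt\beta\,\xi'_x+\sqrt{1-\beta}\,\xi_{i(x)}-\xi_0)_x\big),$$
where the $\xi'_x$ are further independent standard normal variables.

As a function of $\phi(x)/\sqrt L$, the factor $\sqrt{\kappa\beta L}\,e^{-\kappa\phi(x)^2/2}$ is $\sqrt{2\pi\beta}$ times an approximate identity. Integrating out the $\xi'_x$ therefore gives
$$\mathbb E\Big[e^{it\xi^{(n)}}\prod_x\sqrt{\kappa\beta L}\,e^{-\kappa\phi(x)^2/2}\Big]\to\mathbb E\Big[e^{it\xi_0}\prod_{l=1}^kw_{i(x_1^l)}\Big].$$
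Two of the points $x_1^l/n$ are at distance $o(1)$ if they are in the same class, and at distance at least $\varepsilon$ otherwise. In the limit, the classes are thus the groups of coinciding points under $\mu^{\otimes k}$. Summing over configurations proves (5.6).

Given $\mu$, the variable $\mathcal W\mu(f)$ is bounded, so (5.6) implies convergence in law. Also $|\widetilde\mu-\widetilde\mu'|\to0$ in probability, because $\widetilde\mu$ is clustered and $\eta<\beta$. Hence $(s,\xi^{(n)},\widetilde\mu)\Rightarrow(s,\xi_0,\mathcal W\mu)$. Insert this in Lemma 5.2, where large $|s|$ contribute uniformly little, and apply Proposition 3.1. □

## 6. Removing the auxiliary field

Proposition 5.1 follows from Lemmas 5.3 and 5.4 and the next lemma.

**Lemma 6.1.** *The only measure $\mathbf Q$ with $\mathcal K\mathbf Q=\mathbf R_C$ is $\mathbf R_{c_1C}$.*

Its proof rests on the following observation.

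**Lemma 6.2.** *Let $\nu_0$ be the law of a random vector in $\mathbb R^k$ whose coordinates are, up to additive constants, quadratic forms in a standard Gaussian vector. If positive measures $\varrho,\varrho'$ satisfy $\varrho*\nu_0*\nu_0=\varrho'*\nu_0*\nu_0$, and this measure is locally finite, then $\varrho=\varrho'$.*

*Proof.* We may assume that the constants vanish. If the forms have symmetric matrices $A_l$, the characteristic function of $\nu_0*\nu_0$ is the reciprocal of the polynomial $\det(\mathrm{Id}-2i\sum_lt_lA_l)$. So there is a differential operator $\mathcal P$ with constant coefficients such that
$$g(y)=\int\mathcal Pg(y+y')\,(\nu_0*\nu_0)(dy')\qquad\text{for all }g\in C_c^\infty.$$
Since $\mathcal Pg$ has compact support, Fubini's theorem applies and gives $\varrho(g)=(\varrho*\nu_0*\nu_0)(\mathcal Pg)$. The same holds for $\varrho'$. □

*Proof of Lemma 6.1.* A Gaussian integral gives
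$$\bar w_p=(1+p\tau)^{-1/2}\exp\Big(-\frac{pj\xi_0^2}{2\beta(1+p\tau)}\Big).$$
Equation (1.3) says that $\gamma\beta(1+\theta\tau)=2\sqrt\alpha$. Hence
$$\bar w_\theta^{1/\theta}=c_1^{-1}\exp\big(-\lambda\xi_0^2/(4\sqrt\alpha)\big).\tag{6.1}$$
Given $\xi_0$, the measure $\mathcal W\Pi$ has the law of $\bar w_\theta^{1/\theta}\Pi$. This is immediate if $\lambda\le2$, and follows from the Poisson marking theorem if $\lambda>2$. By (6.1),
$$\mathcal K\mathbf R_{c_1C}=\mathbf R_C\qquad\text{for every }C>0.$$
Now suppose that $\mathcal K\mathbf Q=\mathbf R_C$. Then $\mathcal K^2\mathbf Q=\mathcal K^2\mathbf R_{c_1C}=\mathbf R_{C/c_1}$.

*The case $\lambda\le2$.* The map $\mathcal W$ multiplies a measure by a positive density. So $\mathbf Q$-almost every $\mu$ is nonzero and has no atoms. On such measures, $\mathcal K$ fixes $\mu/|\mu|$ and adds the independent vector $(\xi_0^2/(4\sqrt\alpha),\log\bar w_1)$ to $(s,\log|\mu|)$. For each Borel set $B$ of probability measures, apply Lemma 6.2 to the distribution of $(s,\log|\mu|)$ on the event $\{\mu/|\mu|\in B\}$. This gives $\mathbf Q=\mathbf R_{c_1C}$.

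*The case $\lambda>2$.* Let $\mathcal M$ be the set of purely atomic measures $\mu=\sum_ia_i\delta_{z_i}$ for which
$$\mathcal Z(\mu)=\lim_{l\to\infty}2^{-l}\sum_ia_i^{\theta+2^{-l}}$$
exists in $(0,\infty)$. For a Poisson process with intensity $b\,a^{-1-\theta}da$, the sum $\sum_{a_i\le1}a_i^p$ has mean $b/(p-\theta)$ and variance $b/(2p-\theta)$. By the Borel–Cantelli lemma, $\mathcal Z=b$ almost surely. Under each $\mathbf R_{C'}$, therefore, $\mu\in\mathcal M$, and given $(s,\mathcal Z)$ the $a_i$ form a Poisson process with intensity $\mathcal Za^{-1-\theta}da$.

In particular, for $\mathbf Q$-almost every $\mu$ we have $\mathcal W\mu\in\mathcal M$ almost surely. Such a $\mu$ is purely atomic. Given $\xi_0$, the terms of $\sum_i(a_iw_i)^p$ are independent, nonnegative and bounded. For $p>\theta$ the series converges, so its mean $\bar w_p\sum_ia_i^p$ is finite. Its variance is at most $\sum_ia_i^{2p}$, which stays bounded as $p\downarrow\theta$. By the Borel–Cantelli lemma again, $\mu\in\mathcal M$ and
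$$\mathcal Z(\mathcal W\mu)=\bar w_\theta\,\mathcal Z(\mu)\quad\text{almost surely}.\tag{6.2}$$
The same computation gives (6.2) for every $\mu\in\mathcal M$.

For $k\ge0$ and a Borel set $B\subset(\mathbb T^2)^k$, define a measure on $\mathbb R^{k+2}$ by
$$\varrho_B[\mathbf Q]=\int\mathbf Q(ds,d\mu)\sum_{i_1,\dots,i_k\ {\rm distinct}}\mathbf 1_B(z_{i_1},\dots,z_{i_k})\,\delta_{(s,\log\mathcal Z(\mu),\log a_{i_1},\dots,\log a_{i_k})}.$$
By (6.2), $\varrho_B[\mathcal K\mathbf Q]=\varrho_B[\mathbf Q]*\nu_0$, where $\nu_0$ is the law of
$$\big(\xi_0^2/(4\sqrt\alpha),\ \log\bar w_\theta,\ \log w_1,\dots,\log w_k\big).$$
The measure $\varrho_B[\mathbf R_{C/c_1}]$ is locally finite, by the Poisson description above. So Lemma 6.2 yields $\varrho_B[\mathbf Q]=\varrho_B[\mathbf R_{c_1C}]$.

For $k=0$, this says that $(s,\mathcal Z)$ has the same distribution under $\mathbf Q$ and $\mathbf R_{c_1C}$. For $k\ge1$, it says that the point process $\{(z_i,a_i)\}$ has the same factorial moment measures under both, conditionally on $(s,\mathcal Z)$. On $\mathbb T^2\times[\varepsilon,\infty)$, the $k$th of these has mass $(\mathcal Z\varepsilon^{-\theta}/\theta)^k$. They therefore determine the conditional law, and $\mathbf Q=\mathbf R_{c_1C}$. □

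## 7. Late points at a deterministic time

*Proof of Theorem 1.3.* Under $\mathbf Q_n$, let $\mu^\infty$ give weight $b_n^{-1}$ to each tuple of unvisited sites. Comparing weights, we have
$$0\le\mu^\kappa-\mu^\infty\le\frac{1+\pi/2}{1+\pi\kappa/2}\,\mu^1.$$
Since $\mu^1$ is tight, we may let $\kappa\to\infty$ in Proposition 5.1. For a bounded interval $I$, we find that under $\mathbf P_I=\mathbf Q_n(\cdot\,|\,s\in I)$,
$$\mu^\infty\Rightarrow C_*e^{-\lambda s}\Pi,\qquad s\text{ uniform on }I\text{ and independent of }\Pi.\tag{7.1}$$

Let $m_0=\lceil\alpha\frac4\pi n^2L^2\rceil-1$, so that $\mathcal L_n(\alpha)$ is the set not visited during $[0,m_0]$. Note that $m=m_0+\frac2\pi un^2s+O(1)$. Put $m_*=\lfloor n^2\sqrt L\rfloor$, and write $p_i$ for the transition probabilities of the walk. Given $m$, the first $m-m_*$ steps of the bridge have density
$$p_{m_*}(X_{m-m_*},0)/p_m(0,0)=1+o(1)$$
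with respect to the free walk. We can thus couple the bridge with a free walk independent of $m$, so that they agree up to time $m-m_*$ with probability tending to $1$. Fix a continuous $f\ge0$ and $\varepsilon>0$.

*Lower bound.* Take $I=[\varepsilon,2\varepsilon]$. Then $m-m_*>m_0$, so $\mu_n(f)\ge\mu^\infty(f)$ with probability tending to $1$.

*Upper bound.* Take $I=[-2\varepsilon,-\varepsilon]$. For the free walk, let $\mu_{[a,b]}$ give weight $b_n^{-1}$ to each tuple that is unvisited during $[a,b]$ and has $x_1$ at distance at least $n/L$ from both $X_a$ and $X_b$.

If $d(x,y)\ge n/(2L)$, the standard heat kernel bounds give
$$\mathbf P^y(\mathcal T_n(x)\le m_*)\le\frac{\sum_{i\le2m_*}p_i(y,x)}{\sum_{i\le m_*}p_i(x,x)}\le\frac{C(\sqrt L+\log L)}L.$$
Each half of a bridge of length $m_*$, read from its endpoint, has bounded density with respect to the free walk. So the last $m_*$ steps of our bridge hit a given tuple counted by $\mu_{[0,m-m_*]}$ with conditional probability $o(1)$. They therefore remove a vanishing fraction of the mass of this measure. By (7.1), the measure is tight, and
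$$\mu_{[0,m-m_*]}(f)\le\mu^\infty(f)+o(1)\quad\text{in probability}.\tag{7.2}$$

It remains to bound the mass of the late tuples with $x_1$ within $n/L$ of $0$ or of $X_{m-m_*}$. Call these tuples *exceptional*. Sample $m'$ independently, with the law of $m$ under $\mathbf P_{[-4\varepsilon,-3\varepsilon]}$. The measure $\mu_{[m_*,m']}$ is a copy of $\mu_{[0,m'-m_*]}$ translated by the independent point $X_{m_*}$. It is tight by the preceding paragraph.

The law of $X_{m_*}$ gives mass $O(n^{-2})$ to each site. So does the law of $X_{m-m_*}$ given the path up to time $m'$. Hence the $\mu_{[m_*,m']}$-mass within $n/L$ of $0$ or $X_{m-m_*}$ tends to $0$ in probability. Moreover, with probability tending to $1$, these two points are farther than $2n/L$ from both $X_{m_*}$ and $X_{m'}$. In that case $\mu_{[m_*,m']}$ counts every exceptional tuple. So the exceptional tuples are negligible, and (7.2) gives $\mu_n(f)\le\mu^\infty(f)+o(1)$ in probability.

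By (7.1), every limit point of $\mu_n(f)$ lies stochastically between $e^{-2\lambda\varepsilon}C_*\Pi(f)$ and $e^{2\lambda\varepsilon}C_*\Pi(f)$. Letting $\varepsilon\to0$ gives $\mu_n(f)\Rightarrow C_*\Pi(f)$ for every continuous $f\ge0$. This is equivalent to $\mu_n\Rightarrow C_*\Pi$. □

## 8. Complements and unsolved problems

(A) Theorem 1.3 gives a geometric meaning to the change of formula in (1.1). For $\beta\le\beta_c$, the conditional law of the position of a uniformly chosen pair of nearby late points converges to a measure without atoms. For $\beta>\beta_c$ it converges to $\Pi/|\Pi|$, whose atoms have Poisson–Dirichlet weights with parameter $\beta/(2\beta-\beta_c)$.

(B) For $\lambda>2$, the constant $C_*$ is expressed in Section 4 through a fractional moment that involves the cluster law $\nu$. We do not have a closed form for it.

(C) Our results treat one triple $(\alpha,\beta,j)$ at a time. We expect the convergence to hold jointly, with $-h$ the scaling limit of the centered occupation field of the walk, but have not proved this. It would also be interesting to describe the crossover between the three regimes when $\beta\to\beta_c$ as $n\to\infty$.
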